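\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\Pone{{\PP^1}}
\newcommand\OO{\mathcal{O}}
\newcommand\VV{\mathcal{V}}
\newcommand\EE{\mathcal{E}}
\newcommand\Adm{\mathcal{A}}
\newcommand\kb{{\bar k}}
\newcommand\rto{\dashrightarrow}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[R-equivalence and zero-cycles]{R-equivalence and zero-cycles on intersections of two quadrics}
\author{Claude}
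\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study smooth complete intersections of two quadrics of dimension
  at least two over a field of characteristic zero. We prove that two
  rational points are $R$-equivalent if and only if they are
  rationally equivalent, and that every zero-cycle of degree one is
  equivalent to a rational point. Consequently, over a number field
  there are only finitely many $R$-equivalence classes, in every
  dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero. The rational points on a
smooth quadric of positive dimension over $k$ are parametrized by
projecting from one of them. In particular, any two of them lie on a
rational curve. On other varieties several parametrizations may be
needed, and Manin introduced an invariant which measures this
\cite{Man86}. Two rational points of a projective variety $X$ are
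\emph{$R$-equivalent} if they are joined by a chain of $k$-morphisms
$\Pone\to X$, each linking the image of $0$ to the image of $\infty$.
We write $X(k)/R$ for the set of classes and $[x]$ for the class of
$x$.

A coarser invariant is the Chow group $\CH_0(X)$ of zero-cycles modulo
rational equivalence. Here curves of any genus and closed points of any
degree are allowed. Let $A_0(X)$ be the subgroup of classes of degree
zero. There is a natural map
\begin{equation}\label{eq:cycle}
  X(k)/R\longrightarrow\{\zeta\in\CH_0(X)\mid \deg\zeta=1\}.
\end{equation}
The right side is accessible by $K$-theory and Galois cohomology. To
control the left side, one has to construct rational curves over $k$.
The following are among the basic problems of the subject (see
\cite{CT11} for a survey).

\begin{question}\label{q:main}
  Let $X$ be a smooth projective geometrically rational variety over
  $k$. For which $X$ is \eqref{eq:cycle} bijective? Is $X(k)/R$ finite
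  when $k$ is a number field?
\end{question}

After quadrics, the first case to consider is that of a smooth
complete intersection of two quadrics
\begin{equation}\label{eq:X}
  X=\{f=g=0\}\subset\PP^n,\qquad n\ge4.
\end{equation}
Its arithmetic was studied systematically by Colliot-Th\'el\`ene,
Sansuc and Swinnerton-Dyer \cite{CTSSD87}. They treat $R$-equivalence
over local and global fields when $n$ is large, and for special $X$,
such as those containing a pair of conjugate lines.
Table~\ref{tab:overview} lists earlier results on
Question~\ref{q:main} for the varieties \eqref{eq:X}.

\begin{table}[htbp]\centering\small
\begin{tabular}{|c|c|c|c|}
  \hline
  $X$ & ground field & type of result & reference\\
  \hline\hline
  $n=4$, conic bundle & arbitrary & \eqref{eq:cycle} bijective &
  \cite{CTC79}, \cite{CTSk87}\\
  $n=4$ & arbitrary & torsors rational & \cite{TZ26}\\
  \hline
  $n$ large, or $X$ special & number field & $X(k)/R$ finite & \cite{CTSSD87}\\
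  $n\ge4$ & local & $X(k)/R$ finite & \cite{Kol99}\\
  $n\ge4$ & number field & $A_0(X)$ finite &
  \cite{Blo81}, \cite{CTSk93}, \cite{PS95}\\
  \hline
  $n\ge4$ & arbitrary & \eqref{eq:cycle} bijective & this paper\\
  $n\ge4$ & number field & $X(k)/R$ finite & this paper\\
  \hline
\end{tabular}
\smallskip
\caption{Results for intersections of two quadrics}
\label{tab:overview}
\end{table}

For $n=4$, the variety $X$ is a quartic Del Pezzo surface, and one can
use universal torsors. Tschinkel and Zhang have recently shown that
these are rational as soon as they have a rational point \cite{TZ26}.
It follows that they separate the $R$-equivalence classes, and that
there are finitely many classes over a number field. For $n\ge5$, the
Picard group is generated by the hyperplane class. The universal
torsor is then the punctured affine cone over $X$ and gives no
information. Our result applies to all $n$ at once.

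\begin{theorem}\label{thm:main}
  Let $X\subset\PP^n$, $n\ge4$, be a smooth complete intersection of
  two quadrics over a field $k$ of characteristic zero. Then the map
  \eqref{eq:cycle} is bijective. In particular, the choice of a
  rational point identifies $X(k)/R$ with $A_0(X)$, an abelian group
  annihilated by $2$.
\end{theorem}

\begin{cor}\label{cor:main}
  Let $X$ be as in Theorem~\ref{thm:main}.
  \begin{enumerate}
  \item\label{item:finite} If $k$ is a number field, then $X(k)/R$ is
    finite.
  \item\label{item:odd} If $L/k$ has odd degree, then
    $X(k)/R\to X(L)/R$ is injective.
  \item\label{item:universal} The set $X(K)/R$ consists of one element
    for every field $K\supset k$ if and only if
    $\deg:\CH_0(X_K)\to\ZZ$ is an isomorphism for every such $K$.
  \end{enumerate}
\end{cor}

To our knowledge, both the injectivity of \eqref{eq:cycle} and
statement~(\ref{item:finite}) were open already for threefolds in
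$\PP^5$.

The proof makes divisors on the line parametrizing the pencil of
quadrics act on $X(k)/R$. We regard the pencil as a quadratic form on
a trivial vector bundle over $\Pone$ and modify this bundle along a
divisor, as in Kneser's method of neighbouring lattices \cite{Kne57}.
In general, the new bundle is again trivial and is canonically
isometric to the old one. A point of $X$ which survives the
modification is thus carried to another point of $X$. The relation
between intersections of two quadrics and bundles on curves is
classical, see \cite{DR76} and \cite{Bho84}. The translation of
rational equivalence into values of a quadratic form over $k(\Pone)$
is due to Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk93}. The new
step is the passage from such values back to rational curves on $X$.

Section~\ref{sec:geometry} recalls the quadric bundle attached to a
point of $X$ and introduces the varieties which parametrize our
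modifications. Section~\ref{sec:maps} explains how to evaluate a
rational map, up to $R$-equivalence, at a point where it is not
defined. The modifications are constructed in
Section~\ref{sec:neighbours}, and the resulting action in
Section~\ref{sec:action}. We prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:main} in Section~\ref{sec:proof} and conclude with
two examples in Section~\ref{sec:examples}.

\section{Geometric background}\label{sec:geometry}

Write $\PP^n=\PP(V)$. We use the same letter for a point of $\PP(V)$
and for a vector representing it. We view
\[\Phi=sf+tg,\qquad (s:t)\in\Pone,\]
as a quadratic form on $\VV=V\otimes\OO_\Pone$ with values in
$\OO(1)$, and put
\[B(v,w)=\Phi(v+w)-\Phi(v)-\Phi(w).\]
Since $X$ is smooth, the discriminant divisor $\Delta\subset\Pone$ of
$\Phi$ consists of $n+1$ distinct geometric points
$\lambda_0,\dots,\lambda_n$. The kernel of $\Phi$ at $\lambda_i$ is
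spanned by one vector $e_i$, and $e_0,\dots,e_n$ is a basis of $V_\kb$
in which $f$ and $g$ are diagonal \cite[Proposition~2.1]{Rei72}.

Let $x\in X(K)$ for a field $K\supset k$. By smoothness at $x$, the
map $B(x,\cdot):V_K\to H^0(\OO(1))$ is surjective. Its kernel $V_x$
has dimension $n-1$ and contains $x$. Let $x^\perp\subset\VV$ be the
kernel of $B(x,\cdot):\VV\to\OO(1)$, and let
\begin{equation}\label{eq:E}
  \EE_x=x^\perp/\OO x\cong\OO^{m-1}\oplus\OO(-1),\qquad m=n-1\ge3.
\end{equation}
The form $\Phi$ induces a form $q_x:\EE_x\to\OO(1)$, which defines a
quadric bundle $\pi:Q_x\to\Pone$ inside the bundle $\PP(\EE_x)$ of
lines in $\EE_x$. A point of $Q_x$ above $u\in\Pone$ is a line
$\ell\subset\PP^n$ through $x$ on the quadric $\{\Phi_u=0\}$. This
construction is standard, see \cite[Section~3]{CTSSD87} and
\cite[Section~4]{HT21}.

\begin{lemma}\label{lem:geometry}
  The quadric bundle $Q_x$ has the following properties:
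  \begin{enumerate}
  \item\label{item:fibres} Its fibres are smooth outside $\Delta$ and
    have corank one over $\Delta$.
  \item\label{item:vertex} If the value at $\lambda_i$ of a local
    section $z$ of $\EE_x$ spans the kernel of $q_x$, then $q_x(z)$
    has a simple zero at $\lambda_i$.
  \item\label{item:smooth} $Q_x$ is smooth and geometrically
    irreducible.
  \item\label{item:beta} Sending $\ell$ to its second point of
    intersection with $X$ defines a birational map
    $\beta_x:Q_x\rto X_K$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Locally on $\Pone$, the form $\Phi$ is the orthogonal sum of $q_x$
  and a hyperbolic plane containing $x$. Hence $q_x$ is non-degenerate
  outside $\Delta$. Near $\lambda_i$, it has the shape
  $\langle a_1,\dots,a_{m-1},\tau a_m\rangle$, with units $a_j$ and a
  local parameter $\tau$. This gives (\ref{item:fibres}),
  (\ref{item:vertex}) and (\ref{item:smooth}).

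  For general $x'\in X$, the linear form $B(x,x')$ is non-zero. If $u$
  is its zero, the line $\langle x,x'\rangle$ lies on $\{\Phi_u=0\}$
  and meets $X$ only in $x$ and $x'$. Since $X$ and $Q_x$ both have
  dimension $n-2$, this proves (\ref{item:beta}).
\end{proof}

Let $F_x\to Q_x$ be the $\Pone$-bundle of \emph{flags}
$\eta=(\ell,y)$, where $y$ is a point of $\ell$. As $x$ varies, the
$F_x$ form a projective variety $F\to X\times\Pone$ which is smooth
over $X$.

Identify $\PP^N$ with the space of effective divisors of degree $N$ on
$\Pone$. Our auxiliary varieties are
\[Z_N=\{(x,D,\eta)\mid x\in X,\ D\in\PP^N,\ \eta:D\to F_x
\text{ a section over } D\}\]
and
\[Z_{M,N}=\{(x,D,E,\eta)\mid D\in\PP^M,\ E\in\PP^N,\
(x,D+E,\eta)\in Z_{M+N}\}.\]
They are Weil restrictions of $F$ along universal divisors, and they
are quasi-projective. We have $Z_0=X$, $Z_1=F$ and $Z_{0,N}=Z_N$.
Let $p:Z_N\to X$ be the projection.

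\begin{lemma}\label{lem:Z}
  The varieties $Z_{M,N}$ are smooth and geometrically irreducible.
  The morphism $Z_N\to\PP^N$ is proper over the open set of reduced
  divisors.
\end{lemma}

\begin{proof}
  We work over $\kb$. The morphism $F\to X\times\Pone$ is smooth
  except above the vertices of the singular fibres of the $Q_x$. Let
  $(x,D,E,\eta)\in Z_{M,N}$, and suppose that $\eta$ lies above a
  vertex at exactly $r$ points of $D+E$. By
  Lemma~\ref{lem:geometry}(\ref{item:vertex}), these points have
  multiplicity one in $D+E$. \'Etale locally, we can split them off
  the divisors. Then $Z_{M,N}$ becomes the fibre product over $X$ of
  $r$ copies of $F$ with a Weil restriction of the smooth locus of
  $F\to X\times\Pone$. The last factor is smooth over
  $X\times\PP^{M'}\times\PP^{N'}$, where $M'+N'=M+N-r$. Hence
  $Z_{M,N}$ is smooth.

  This description also shows that the points with $D+E$ reduced are
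  dense. They form the image of an open subset of the $(M+N)$-fold
  fibre power of $F$ over $X$, which is irreducible. Finally, over the
  reduced divisors, $Z_N$ is \'etale locally a fibre product of
  pull-backs of the proper morphism $F\to X\times\Pone$, and $X$ is
  proper.
\end{proof}

\section{Rational maps and R-equivalence}\label{sec:maps}

Our constructions will give only rational maps, while we need their
values at all rational points. The following lemma is well known, see
\cite{KS15} for a general framework. Here, varieties are
quasi-projective and irreducible, and maps are defined over $k$.

\begin{lemma}\label{lem:maps}
  To every rational map $\phi:S\rto X$ from a smooth variety one can
  attach a map $\phi_R:S(k)\to X(k)/R$ such that:
  \begin{enumerate}
  \item\label{item:value} If $\phi$ is defined at $a\in S(k)$, then
    $\phi_R(a)=[\phi(a)]$.
  \item\label{item:pull} If $\psi:S'\to S$ is a morphism of smooth
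    varieties whose image meets the domain of $\phi$, then
    $(\phi\circ\psi)_R=\phi_R\circ\psi$.
  \item\label{item:line} For every morphism $\psi:\Pone\to S$, we have
    $\phi_R(\psi(0))=\phi_R(\psi(\infty))$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Choose a smooth projective compactification $\bar S$ of $S$. Resolve
  $\phi$ to a morphism $\tilde\phi:\tilde S\to X$ by blowing up smooth
  centres outside the domain of $\phi$. Every $a\in\bar S(k)$ lifts to
  some $\tilde a\in\tilde S(k)$, and $\tilde S(k)/R\to\bar S(k)/R$ is
  bijective \cite[Proposition~10]{CTS77}. We put
  $\phi_R(a)=[\tilde\phi(\tilde a)]$. This is independent of
  $\tilde a$, is not changed by further blow-ups, and satisfies
  (\ref{item:value}) and (\ref{item:line}).

  In (\ref{item:pull}), let $\tilde S'$ be the model chosen for
  $\phi\circ\psi$. Then $\psi$ lifts to a rational map
  $\tilde S'\rto\tilde S$, which becomes a morphism after further
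  blow-ups. It sends a lift of $a'\in S'(k)$ to a lift of $\psi(a')$,
  as required. The case where $\psi$ is the identity shows that
  $\phi_R$ does not depend on the choices.
\end{proof}

\section{Neighbours of the pencil}\label{sec:neighbours}

We first construct rational maps $\mu:Z_N\rto X$, and then establish
the identities which they satisfy.

For a rational section $z$ of $\VV$ with $\Phi(z)\ne0$, let
\[r_z(v)=v-\frac{B(v,z)}{\Phi(z)}\,z\]
be the reflection in $z$. It is an isometry of the generic fibre of
$\VV$ and depends only on the line spanned by $z$.

Let $(x,D,\eta)\in Z_N(K)$ with $\eta=(\ell,y)$, and assume that $D$
is disjoint from $\Delta$. Near a point of $D$, trivialize $\OO(1)$
and let $d$ be an equation of $D$. There is a local section $z$ of
$\VV$ such that
\begin{equation}\label{eq:lift}
  z|_D \text{ spans } y,\qquad \Phi(z) \text{ is an equation of } D.
\end{equation}
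Indeed, take any lift $z_0$ of $y$ and write $\Phi(z_0)=ad$. Choose
$v_0$ with $B(v_0,z_0)=1$. Then $z=z_0+(1-a)dv_0$ satisfies
$\Phi(z)\equiv d\pmod{d^2}$. The \emph{neighbour} $\VV(D,y)$ is the
subsheaf of the generic fibre of $\VV$ which equals $r_z\VV$ near each
point of $D$, and equals $\VV$ outside $D$.

\begin{lemma}\label{lem:neighbour}
  The sheaf $\VV(D,y)$ does not depend on the choice of $z$. It is a
  vector bundle on which $\Phi$ takes values in $\OO(1)$, and $x$ is
  one of its global sections.
\end{lemma}

\begin{proof}
  Work near a point of $D$, and let $\VV_y\subset\VV$ consist of the
  sections orthogonal to $y$ modulo $d$. It contains $z$ and $x$, and
  $r_z\VV_y=\VV_y$. Choose $v$ with $B(v,z)=1$, so that
  $\VV=\VV_y+\OO v$. The vector $\tilde y=z-\Phi(z)v$ lifts $y$, and
  \[\Phi(\tilde y)=\Phi(z)^2\Phi(v)\equiv0\pmod{d^2},\qquad
  r_z(v)=-\tilde y/\Phi(z).\]
  Hence $r_z\VV=\VV_y+\OO\,\tilde y/d$. Up to a unit, any other lift
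  of $y$ which is isotropic modulo $d^2$ is of the form $\tilde y+dw$
  with $B(\tilde y,w)\equiv0\pmod d$, that is, with $w\in\VV_y$. So
  $r_z\VV$ depends only on $y$. The remaining claims hold because
  $r_z$ is an isometry and $x\in\VV_y$.
\end{proof}

Call an isometry of the generic fibre of $\VV$ \emph{normalized} if,
for each $i$, it is regular at $\lambda_i$ and its value there fixes
$e_i$. The normalized isometries form a group.

\begin{lemma}\label{lem:gamma}
  If the bundle $\VV'=\VV(D,y)$ is trivial, then there is a unique
  normalized isometry $\gamma$ with $\gamma\VV=\VV'$.
\end{lemma}

\begin{proof}
  By Galois descent, we may assume that $K$ is algebraically closed.
  As $\VV'$ is trivial and agrees with $\VV$ near $\lambda_i$, it has
  a unique global section $e_i'$ with $e_i'(\lambda_i)=e_i$. We must
  have $\gamma(e_i)=e_i'$, which proves uniqueness.

  For $i\ne j$, the section $B(e_i',e_j')$ of $\OO(1)$ vanishes at
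  both $\lambda_i$ and $\lambda_j$, so it is zero. Near $\lambda_i$,
  write $e_i'=e_i+\tau v$ with a local parameter $\tau$. Then
  \[\Phi(e_i')-\Phi(e_i)=\tau B(e_i,v)+\tau^2\Phi(v)\]
  is a section of $\OO(1)$ with a double zero, so it is zero as well.
  Thus $e_i\mapsto e_i'$ is an isometry. It is an injective map
  between trivial bundles of the same rank, hence an isomorphism.
\end{proof}

We say that $(x,D,\eta)$ is \emph{good} if $D$ is disjoint from
$\Delta$, if $y\ne x$ at every point of $D$, and if $\VV(D,y)$ is
trivial. In this case, $\gamma^{-1}x$ is a non-zero global section of
$\VV$, that is, a vector of $V_K$, and $\Phi$ vanishes on it. We obtain
a point
\begin{equation}\label{eq:mu}
  \mu(x,D,\eta)=\gamma^{-1}x\in X(K).
\end{equation}

The construction of $\VV(D,y)$ works without change for the universal
family over the open subset of $Z_N$ where $D\cap\Delta=\emptyset$.
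Triviality is an open condition in families of vector bundles on
$\Pone$, so the good points form an open set. Over this set, the direct
image of the neighbour is locally free and commutes with base change,
and evaluation at $\lambda_i$ is an isomorphism. Hence the $e_i'$ vary
regularly, and $\mu$ is a morphism on the good locus. By uniqueness,
it is defined over $k$.

\begin{lemma}\label{lem:identities}
  The following hold over every field $K\supset k$.
  \begin{enumerate}
  \item\label{item:reflection} Let $(x,D,\eta)\in Z_N(K)$, with $D$
    disjoint from $\Delta$ and $y$ nowhere equal to $x$. Suppose that
    $z\in H^0(\VV(h))$ spans $y$ along $D$ and that $\dv\Phi(z)=D$.
    Then $(x,D,\eta)$ is good, and $\mu(x,D,\eta)=r_z(x)$.
  \item\label{item:composition} Let $(x,D,E,\eta)\in Z_{M,N}(K)$, with
    $D$ and $E$ disjoint. Suppose that $(x,D,\eta|_D)$ is good, with
    isometry $\gamma$ and image $x'$. Then $(x,D+E,\eta)$ is good if
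    and only if $(x',E,\gamma^{-1}\eta|_E)$ is good, and in this case
    \[\mu(x,D+E,\eta)=\mu(x',E,\gamma^{-1}\eta|_E).\]
  \item\label{item:inverse} If $(x,D,\eta)$ is good, with image $x'$,
    then there is a good point $(x',D,\eta')\in Z_N(K)$ with image $x$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In (\ref{item:reflection}), the reflection $r_z$ is regular outside
  $D$, so $r_z\VV=\VV(D,y)$ on all of $\Pone$. It is normalized
  because $B(e_i,z)$ vanishes at $\lambda_i$. Hence $\gamma=r_z$.

  In (\ref{item:composition}), $\gamma$ restricts to an automorphism
  of $(\VV,\Phi)$ outside $D$ which sends $x'$ to $x$. Comparing near
  $D$, near $E$ and elsewhere, we find
  \[\VV(D+E,y)=\gamma\,\VV(E,\gamma^{-1}y|_E).\]
  So one neighbour is trivial if and only if the other is. If
  $\gamma'$ is the normalized isometry attached to the second, then
  $\gamma\gamma'$ is the one attached to the first.

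  For (\ref{item:inverse}), take $z$ as in \eqref{eq:lift}. Near $D$,
  the sections $x,z$ span a subbundle of $\VV$ of rank two. It is
  preserved by $r_z$, because $B(x,z)/\Phi(z)$ is regular. Hence it is
  also a subbundle of $r_z\VV=\gamma\VV$. Therefore, $x'$ and
  $z'=\gamma^{-1}z$ span a subbundle of $\VV$ of rank two, which is
  totally isotropic along $D$. Let $\eta'=(\ell',y')$ be the
  restriction of $(\langle x',z'\rangle,z')$ to $D$. Near $D$, we have
  \[r_{z'}\VV=\gamma^{-1}r_z\gamma\VV=\gamma^{-1}\VV.\]
  Thus $\VV(D,y')=\gamma^{-1}\VV$ everywhere, and the isometry
  attached to $(x',D,\eta')$ is $\gamma^{-1}$.
\end{proof}

\begin{lemma}\label{lem:good}
  Good points exist:
  \begin{enumerate}
  \item\label{item:one} For every $x\in X(K)$, a general flag
    $(\ell,y)\in F_x\subset Z_1$ is good, and its image under $\mu$ is
    $\beta_x(\ell)$.
  \item\label{item:many} At a general point of $Z_{M,N}$, the divisors
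    $D$ and $E$ are disjoint, and both $(x,D,\eta|_D)$ and
    $(x,D+E,\eta)$ are good.
  \end{enumerate}
\end{lemma}

\begin{proof}
  A general flag lies above a point $u\notin\Delta$ and has
  $\ell=\langle x,x'\rangle$, where $x'\in X$ and $B(x,x')$ is a
  non-zero linear form vanishing at $u$. After scaling $x'$, the point
  $y$ is spanned by $z=x-x'$. Since
  \[\Phi(z)=B(x,z)=-B(x,x'),\]
  Lemma~\ref{lem:identities}(\ref{item:reflection}) applies with
  $h=0$, and $r_z(x)=x'$. This is (\ref{item:one}).

  Let $(x,D,\eta)$ be a good $\kb$-point, with isometry $\gamma$ and
  image $x'$. Choose a good flag of $F_{x'}$ above a point $u\notin D$
  and transport it by $\gamma$. By
  Lemma~\ref{lem:identities}(\ref{item:composition}), this extends
  $(x,D,\eta)$ to a good point with divisor $D+u$. Starting from $D=0$
  and repeating this $M+N$ times, we obtain one point as in
  (\ref{item:many}). This suffices, by Lemma~\ref{lem:Z}.
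\end{proof}

In view of Lemmas~\ref{lem:Z}, \ref{lem:maps} and \ref{lem:good}, we
now have maps
\[\mu_R:Z_N(k)\to X(k)/R\]
defined on all rational points, good or not.

\section{An action of divisors}\label{sec:action}

A closed point $P\in\Pone$ is called \emph{admissible} if it lies in
$\Delta$, or if $\Phi_P$ has Witt index at least two over $k(P)$. Let
$x\in X(k)$. By Witt cancellation, $P$ is admissible if and only if the
fibre $Q_{x,P}$ has a $k(P)$-point.

\begin{lemma}\label{lem:T}
  For every admissible $P$, there is a map $T_P:X(k)/R\to X(k)/R$ such
  that
  \[T_P[x]=\mu_R(x,P,\eta)\]
  for all $x\in X(k)$ and all $k(P)$-points $\eta$ of the fibre
  $F_{x,P}$.
\end{lemma}

\begin{proof}
  Put $L=k(P)$ and $N=\deg P$, and let $Z_P$ be the fibre of
  $Z_N\to\PP^N$ above $P$. It is proper, and the fibre of $Z_P\to X$
  above $x$ is $\Res_{L/k}F_{x,P}$. By
  Lemma~\ref{lem:maps}(\ref{item:line}), it is enough to show that
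  $Z_P(k)/R\to X(k)/R$ is bijective. It is surjective since $P$ is
  admissible.

  The quadric $Q_{x,P}$ is either smooth of positive dimension or a
  cone with a rational vertex. So all its $L$-points are
  $R$-equivalent, and the same holds for the projective bundle
  $F_{x,P}$. An $L$-morphism $\PP^1_L\to F_{x,P}$ is the same as a
  $k$-morphism $\Pone\to\Res_{L/k}F_{x,P}$. Hence all $k$-points of
  $Z_P$ above $x$ are $R$-equivalent.

  It remains to lift a morphism $\Pone\to X$ to $Z_P$. It lifts at the
  generic point, by Witt cancellation over $L(\Pone)$ if
  $P\notin\Delta$, and by means of the vertex if $P\in\Delta$. The
  lift extends by properness.
\end{proof}

\begin{lemma}\label{lem:limit}
  Let $S$ be a smooth variety, $a\in S(k)$, and let $\psi:S\rto Z_N$
  be a rational map whose image meets the good locus. Suppose that the
  induced map $S\rto\PP^N$ is defined at $a$ and that its value is a
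  closed point $P\in\Pone$ of degree $N$. Then $P$ is admissible, and
  \[(\mu\circ\psi)_R(a)=T_P\big((p\circ\psi)_R(a)\big).\]
\end{lemma}

\begin{proof}
  Choose a smooth curve in $S$ through $a$ which meets the open set
  where $\psi$ is defined and good. By
  Lemma~\ref{lem:maps}(\ref{item:pull}), we may replace $S$ by this
  curve. Since $P$ is reduced, Lemma~\ref{lem:Z} shows that $\psi$
  extends to $a$, with value $(x,P,\eta)$, say. By
  Lemma~\ref{lem:maps}, the left side is $\mu_R(x,P,\eta)$ and the
  right side is $T_P[x]$.
\end{proof}

For $x\in X(k)$, we call $z\in H^0(\EE_x(h))$ \emph{primitive} if it
vanishes nowhere and $q_x(z)\ne0$. Then $h\ge0$, and
\[D_z=\dv q_x(z)\]
is an effective divisor of degree $2h+1$, all of whose points are
admissible.

\begin{lemma}\label{lem:relations}
  The maps $T_P$ are commuting involutions. If $x\in X(k)$, and if
  $z\in H^0(\EE_x(h))$ is primitive with $D_z=\sum n_PP$, then
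  \[\Big(\prod_PT_P^{n_P}\Big)[x]=[x].\]
\end{lemma}

\begin{proof}
  We proceed in three steps.
  \begin{enumerate}
  \item By Lemma~\ref{lem:good}(\ref{item:many}) and
    Lemma~\ref{lem:identities}(\ref{item:composition}), there is a
    rational map
    \[\psi:Z_{M,N}\rto Z_N,\qquad
    (x,D,E,\eta)\mapsto(x',E,\gamma^{-1}\eta|_E),\]
    with good general value. The maps $\mu\circ\psi$ and $p\circ\psi$
    are the composites of $\mu$ with the natural morphisms from
    $Z_{M,N}$ to $Z_{M+N}$ and to $Z_M$, respectively. Apply
    Lemma~\ref{lem:limit} at a $k$-point $(x,D,P,\eta)$, where $P$ is
    a closed point, possibly lying in $D$. Together with
    Lemma~\ref{lem:maps}(\ref{item:pull}), this gives
    \[\mu_R(x,D+P,\eta)=T_P\,\mu_R(x,D,\eta|_D).\]
    By induction,
    \begin{equation}\label{eq:product}
      \mu_R(x,P_1+\dots+P_r,\eta)=T_{P_r}\cdots T_{P_1}[x],
    \end{equation}
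    with repetitions allowed. For distinct admissible $P_1,P_2$, there
    is a section $\eta$ over $P_1+P_2$ for every $x$. So $T_{P_1}$ and
    $T_{P_2}$ commute.
  \item Lemma~\ref{lem:identities}(\ref{item:inverse}), applied to the
    generic point of $Z_N$, gives a rational map $\psi:Z_N\rto Z_N$
    over $\PP^N$ with good general value, such that $p\circ\psi=\mu$
    and $\mu\circ\psi=p$. Lemma~\ref{lem:limit} at a point
    $(x,P,\eta)$ yields $[x]=T_PT_P[x]$.
  \item Since $H^1(\OO(h))=0$, the section $z$ lifts to
    $H^0(x^\perp(h))$. These spaces form a vector bundle over $X$. Let
    $S$ be the open subset of its total space consisting of the pairs
    $(x,z)$ such that $z$ is primitive modulo $x$. We have a morphism
    \[\psi:S\to Z_{2h+1},\qquad
    (x,z)\mapsto\big(x,D_z,(\langle x,z\rangle,z)|_{D_z}\big).\]

    For a general pair, $D_z$ is disjoint from $\Delta$. To see this,
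    fix $i$ and choose $x\in X(\kb)$ with $B(x,e_i)\ne0$. Then $V_x$
    embeds into $V_\kb/\langle e_i\rangle$, on which
    $\Phi_{\lambda_i}$ is non-degenerate. As $n-1>n/2$, some
    $v\in V_x$ has $\Phi_{\lambda_i}(v)\ne0$. Multiplying $v$ by a
    general binary form of degree $h$, we see that the condition
    $\Phi(z)(\lambda_i)\ne0$ defines a non-empty open subset of the
    vector bundle.

    At a general pair,
    Lemma~\ref{lem:identities}(\ref{item:reflection}) now gives
    $\mu(\psi(x,z))=r_z(x)=x$, because $B(x,z)=0$. Thus
    $\mu\circ\psi$ is the projection $S\to X$. By
    Lemma~\ref{lem:maps}, we have $\mu_R(\psi(x,z))=[x]$ for
    \emph{every} $(x,z)\in S(k)$. The claim follows from
    \eqref{eq:product}.\qedhere
  \end{enumerate}
\end{proof}

Let $\Adm$ be the $\ZZ/2\ZZ$-vector space with basis the admissible
points, regarded as a subgroup of the divisors on $\Pone$ modulo $2$.
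Lemma~\ref{lem:relations} provides an action $D\mapsto T_D$ of $\Adm$
on $X(k)/R$, in which the divisors $D_z$ attached to $x$ fix $[x]$.

\section{Completion of the proof}\label{sec:proof}

By the theorem of Amer and Brumer \cite{Ame76}, \cite{Bru78}, the
variety $X$ has a rational point if and only if $\Phi$ is isotropic
over $k(\Pone)$. By Springer's theorem, an anisotropic form stays
anisotropic in extensions of odd degree \cite[VII.2.7]{Lam05}. So if
$X(k)$ is empty, then both sides of \eqref{eq:cycle} are empty.

From now on, we fix $x\in X(k)$ and omit it from the notation for
$\EE_x$, $q_x$, $Q_x$ and $\beta_x$. Both $R$-equivalence and $\CH_0$
are invariant under birational morphisms of smooth projective
varieties (\cite[Proposition~10]{CTS77}, \cite[Proposition~6.3]{CTC79}).
Resolving $\beta$, we see that $\beta_R$ induces a bijection
$Q(k)/R\to X(k)/R$, and that it suffices to prove
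Theorem~\ref{thm:main} for $Q$ in place of $X$.

If a closed point of $Q$ has odd degree over its image $P$, then $P$
is admissible, again by Springer's theorem. Hence we have a
homomorphism
\[\zeta\mapsto\bar\zeta=\pi_*\zeta\bmod2\]
from zero-cycles on $Q$ onto $\Adm$. The next lemma is part of the
description of $A_0(Q)$ in \cite{CTSk93}.

\begin{lemma}\label{lem:principal}
  If $\zeta$ is rationally equivalent to zero, then $\bar\zeta$ is a
  sum of divisors $D_z$ with $z$ primitive.
\end{lemma}

\begin{proof}
  We may assume that $\zeta=\dv(a)$, where $a$ is a non-zero rational
  function on an integral curve $C\subset Q$. If $C$ lies in a fibre,
  then $\pi_*\zeta=0$. Otherwise $\pi_*\zeta=\dv N(a)$, where $N$ is
  the norm from $k(C)$ to $k(\Pone)$. Let $r$ be the degree of this
  extension.

  The form $q/s$ over $k(\Pone)$ is isotropic over $k(C)$, so it
  represents both $a$ and $1$ there. Knebusch's norm principle states
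  that the norm of a non-zero value of a non-degenerate form, in an
  extension of degree $r$, is a product of $r$ values over the ground
  field \cite[VII.5.1]{Lam05}. Thus $N(a)=N(a)N(1)$ is a product of
  $2r$ functions $q(v)/s$, with $v$ a rational section of $\EE$. Each
  $v$ spans a subbundle $\OO(-h)\subset\EE$, and hence determines a
  primitive section $z$. We have
  \[\dv(q(v)/s)\equiv D_z+\dv(s)\pmod2,\]
  and the $2r$ copies of $\dv(s)$ cancel.
\end{proof}

By Lemmas~\ref{lem:relations} and \ref{lem:principal}, the map
\[\theta:\CH_0(Q)\to X(k)/R,\qquad \theta(\zeta)=T_{\bar\zeta}[x],\]
is well defined. Let $\ell\in Q(k)$ lie above $u$, and lift it to a
flag $\eta\in F_x(k)$. By Lemma~\ref{lem:good}(\ref{item:one}) and
Lemma~\ref{lem:maps}(\ref{item:pull}), applied to $F_x\to Z_1$ and to
$F_x\to Q$, we have
\begin{equation}\label{eq:theta}
  \theta(\ell)=T_u[x]=\mu_R(x,u,\eta)=\beta_R(\ell).
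\end{equation}
Hence the class of $\ell$ in $\CH_0(Q)$ determines its
$R$-equivalence class, and \eqref{eq:cycle} is injective.

Surjectivity follows from a descent on the degree, as in the proof of
Springer's theorem and in \cite{CTC79}.

\begin{lemma}\label{lem:surjective}
  We have $2A_0(Q)=0$, and every class of degree one in $\CH_0(Q)$
  contains a rational point.
\end{lemma}

\begin{proof}
  If $q$ is isotropic over $k(\Pone)$, then $Q$ is rational and the
  claims are clear. Assume that it is anisotropic.

  On each fibre $Q_P$, the degree map on $\CH_0$ is injective. For
  smooth quadrics of positive dimension, this is a theorem of Swan and
  Karpenko \cite{Swa89}, \cite{Kar90}. On a cone, every point is joined
  to the vertex by a line. Therefore, the class of a zero-cycle $\zeta$
  on $Q$ depends only on $\pi_*\zeta$.

  The group $\CH_1(\PP(\EE))$ is freely generated by a section and a
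  line in a fibre above a rational point. Let $\kappa\in\CH_0(Q)$ be the
  intersection of this line with $Q$; it has degree two. A line in the
  fibre above $P$ gives a cycle of class $(\deg P)\kappa$ with direct
  image $2P$. Hence there is a surjective homomorphism
  \[c:\Adm\to\CH_0(Q)/\ZZ\kappa,\qquad c(\bar\zeta)=\zeta.\]
  Classes of equal degree which agree modulo $\kappa$ are equal. In
  particular, $2A_0(Q)=0$.

  A primitive $z$ defines a section of $\PP(\EE)$ whose intersection
  with $Q$ has direct image $D_z$. Thus $c_0=c(D_z)$ does not depend on
  $z$. Taking $0\ne z\in H^0(\EE)$, we see that $c_0$ is the class of a
  rational point.

  Let $D$ be a sum of distinct admissible points, of degree $N\ge2$.
  Choose an isotropic line in the fibre of $\EE$ at each of them. By
  \eqref{eq:E},
  \[h^0(\EE(N-1))=mN-1>(m-1)N,\]
  so some non-zero $v\in H^0(\EE(N-1))$ has its values along $D$ in
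  these lines. Then $\dv q(v)=D+D'$, with $D'$ effective of degree
  $N-1$. Removing the zeros of $v$ gives a primitive $z$ with
  $D+D'\equiv D_z\pmod2$. Hence $D'$ modulo $2$ lies in $\Adm$, and
  \[c(D)=c_0+c(D').\]
  By induction, every element of $\CH_0(Q)/\ZZ\kappa$ is one of $0$,
  $c_0$, $c(u)$, $c_0+c(u)$, for an admissible $u\in\Pone(k)$. Those of
  odd degree are $c_0$ and $c(u)$, which are classes of rational
  points.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  For (\ref{item:finite}), we may assume that $X(k)\ne\emptyset$, so
  that $X(k)/R\cong A_0(Q)$. We use the following known theorem: if
  $Y\to\Pone$ is a quadric bundle of positive relative dimension over
  a number field, with $Y$ smooth and all fibres of corank at most
  one, then $A_0(Y)$ is finite. It is due to Bloch in relative
  dimension one \cite{Blo81}, to Colliot-Th\'el\`ene and Skorobogatov
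  in relative dimension two \cite{CTSk93}, and to Parimala and Suresh
  in general \cite{PS95}. By Lemma~\ref{lem:geometry}, it applies to
  $Q$.

  In (\ref{item:odd}), suppose that $x_1,x_2\in X(k)$ are
  $R$-equivalent over $L$. Then $x_1-x_2\in A_0(X)$ is annihilated by
  $[L:k]$ and by $2$. So it is zero, and $[x_1]=[x_2]$.
  Statement~(\ref{item:universal}) follows from Theorem~\ref{thm:main}
  over each $K$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[The group law]
  Suppose that a plane meets $X$ in exactly four rational points
  $x,x_1,x_2,x_3$, and that the zeros $u_1,u_2$ of $B(x,x_1)$,
  $B(x,x_2)$ lie outside $\Delta$. The quadric $\{\Phi_{u_2}=0\}$ cuts
  the plane in the lines $\langle x,x_2\rangle$ and
  $\langle x_1,x_3\rangle$. Applying \eqref{eq:theta} at $x$ and at
  $x_1$, we obtain
  \[[x_1]=T_{u_1}[x],\qquad[x_2]=T_{u_2}[x],\qquad
  [x_3]=T_{u_2}[x_1].\]
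  So $[x_3]=[x_1]+[x_2]$ in the group $X(k)/R$ with origin $[x]$. This
  is the analogue of the chord construction on cubic hypersurfaces.
\end{example}

\begin{example}[Several classes in every dimension]
  For $n\ge4$, let $X\subset\PP^n$ be defined over $\QQ$ by
  \[y_0^2=y_1^2+\dots+y_n^2,\qquad
  16y_1^2=\sum_{i=2}^n(i+7)y_i^2.\]
  The pencil is diagonal with distinct singular members, so $X$ is
  smooth. The function $y_1/y_0$ has neither zeros nor poles on
  $X(\RR)$, and hence its sign is constant on $R$-equivalence classes.
  Therefore, the points $(5:\pm3:4:0:\dots:0)$ are not $R$-equivalent,
  and the finite group $X(\QQ)/R$ is non-trivial for every $n$.
\end{example}

\end{document}
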